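\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{Rm}[thm]{Remark}
\def\ep{\epsilon}
\def\ka{\kappa}
\def\al{\alpha}
\def\la{\lambda}
\def\ti{\tilde}
\def\one{{\bf 1}}
\def\ee{{\bf e}}
\def\sech{{\rm sech}}
\def\Re{{\rm Re}\,}
\def\Im{{\rm Im}\,}
\allowdisplaybreaks

\title{Solitary waves and the smallest ripple for a diatomic Fermi-Pasta-Ulam-Tsingou lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We study near-sonic traveling waves of a diatomic Fermi-Pasta-Ulam-Tsingou (FPUT) lattice. For every mass ratio, the lattice is shown to have true solitary waves, with no ripples at infinity and at most two humps, along a sequence of speeds tending to the speed of sound. For waves with one hump, we find the smallest possible amplitude of the ripples, including the exponent and the leading constant, and construct bounded fronts for all larger amplitudes up to the order of the hump. The constant is analytic in the mass ratio and is nonzero outside a discrete set. The proofs use a center manifold reduction, a conserved energy, and a Volterra equation for the Fourier transform of the wave.
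\end{abstract}

\section{Introduction}

Consider an infinite chain in which two masses $m_1>m_2$ alternate and neighbors are joined by identical springs with a quadratic force. Let $w=m_1/m_2>1$. In the dimensionless variables of \cite{DS}, the displacements satisfy
\[
m_j\ddot y_j=F(y_{j+1}-y_j)-F(y_j-y_{j-1}),\qquad F(r)=r+r^2,
\]
with $m_j=1$ for odd $j$ and $m_j=1/w$ for even $j$. A traveling wave is $y_j=x_1(\tau)$ for odd $j$ and $y_j=x_2(\tau)$ for even $j$, where $\tau=j-ct$. With the strains $r_1(\tau)=x_2(\tau+1)-x_1(\tau)$ and $r_2(\tau)=x_1(\tau+1)-x_2(\tau)$, the equations become
\begin{align}
c^2x_1''=F(r_1(\tau))-F(r_2(\tau-1)),\qquad \frac{c^2}{w}x_2''=F(r_2(\tau))-F(r_1(\tau-1)).\label{tw}
\end{align}
Set
\[
c_0^2=\frac{2w}{1+w},\quad c^2=c_0^2+\ep^2,\quad \mu=\frac{w-1}{w+1},\quad \al=\frac{1+3\mu^2}{12},\quad \ka_0=\frac{\ep}{c_0\sqrt\al}.
\]
For small $\ep>0$, the KdV approximation of both strains is
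\[
R(\tau)=\frac{3\ep^2}{2c_0^2}\,\sech^2\frac{\ka_0\tau}{2}.
\]
It is in resonance with the optical wave whose wave number $s_0$ is the positive root of $c_0^4s^4-2c_0^2(1+w)s^2+4w\sin^2s=0$. We measure the resulting ripples by
\[
I(x)=\limsup_{|\tau|\to\infty}\max\{|r_1(\tau)|,|r_2(\tau)|\},
\]
and call a nonconstant solution with $I(x)=0$ a solitary wave.

Faver and Wright \cite{FW} constructed waves with strains near $R$ and with $I$ small beyond all orders in $\ep$. Faver and Hupkes \cite{FH} applied the theory of Lombardi \cite{L} and obtained all amplitudes from an exponentially small one up to order $\ep^2$, with displacements that may grow linearly. Deng and Sun \cite{DS} excluded this growth for amplitudes $I_0\ep^4$, with $I_0$ fixed. None of these papers bounds the possible amplitudes from below.

Whether the ripples can vanish is Question 1 of \cite{FH}, and the existence of solitary waves in such lattices is listed as open in \cite{F}. Formal and numerical work predicts them at special mass ratios \cite{FH2,Lu,VSWP}. For the fifth-order KdV equation, nonexistence is known \cite{AM}, while an added cubic term produces solitary waves along a sequence of parameters \cite{BGP}.

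Our results are the following. The constant $\Theta(w)$ is defined in \eqref{Theta} by a Volterra equation that does not contain $\ep$.

\begin{thm}\label{T1}
Let $w>1$. There is $\eta_0>0$ such that (1) and (2) hold for every $\nu>0$ and all sufficiently small $\ep>0$.
\begin{itemize}
\item[(1)] For every $I$ with
\[
(|\Theta(w)|+\nu)\,e^{-\pi s_0/\ka_0}\le I\le\eta_0\ep^2,
\]
the system \eqref{tw} has a bounded odd solution $x$ with $I(x)=I$ and $r_j=R+O(I+\ep^3)$ uniformly on $\mathbb R$. It converges exponentially to periodic solutions as $\tau\to\pm\infty$.
\item[(2)] Every solution with $\sup_{j,\tau}|r_j-R|\le\eta_0\ep^2$, symmetric or not, satisfies
\[
I(x)\ge(|\Theta(w)|-\nu)\,e^{-\pi s_0/\ka_0}.
\]
\item[(3)] $\Theta$ is real analytic on $[1,\infty)$, and ${\cal W}=\{w>1:\Theta(w)=0\}$ has only finitely many points in each bounded interval.
\end{itemize}
\end{thm}

\begin{thm}\label{T2}
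For every $w>1$ there is a sequence $\ep_n\to0^+$ for which \eqref{tw} has a bounded odd solitary wave with exponentially decaying strains. Uniformly on $\mathbb R$, either $r_j=R+O(\ep_n^3)$, or
\begin{align}
r_j(\tau)=R(\tau-\tau_n)+R(\tau+\tau_n)+O(\ep_n^3),\qquad \ep_n\tau_n\to\infty.\label{two}
\end{align}
If $w\notin{\cal W}$, then \eqref{two} holds, and one may take
$\ep_n\sim c_0s_0\sqrt{\al/n}$ and $\tau_n\sim\pi n/s_0$.
\end{thm}

\begin{Rm}
We do not determine whether ${\cal W}$ is empty. The numerical results of \cite{FH2} suggest that it may not be. For $w\in{\cal W}$, Theorem \ref{T1} shows only that the smallest amplitude is $o(e^{-\pi s_0/\ka_0})$. The existence statement in Theorem \ref{T2} has no exceptional mass ratios.
\end{Rm}

Let us compare these theorems with earlier work. Part (1) of Theorem \ref{T1} extends the range of amplitudes in \cite{DS} in both directions, and it reaches the optimal lower end, which is not identified in \cite{FH}. For $w\notin{\cal W}$, part (2) shows that the ripples in \cite{FW} never vanish for small $\ep$. Theorem \ref{T2} shows that solitary waves exist nevertheless.

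Two of our ideas have predecessors. Mielke, Holmes and O'Reilly \cite{MHO} obtained multi-loop homoclinic orbits to a reversible saddle-center from the energy and a rapidly turning phase. Baldom\'a, Giralt and Guardia \cite{BGG} used this mechanism in a singular limit of the three-body problem, where the required Stokes constant is shown to be nonzero in \cite{BCGG}. Here we prove that the lattice energy has the sign needed for this mechanism, and a simple alternative removes the need for a nonzero Stokes constant. The passage to a Volterra equation in the wave number was introduced as a formal method by Akylas and Yang \cite{AY}. We justify it for \eqref{tw}.

The paper is organized as follows. Section 2 collects the first integrals and the linear theory. Section 3 derives a four-dimensional system and defines the splitting $d$ of its stable and unstable manifolds. Section 4 computes $d$. Theorem \ref{T1} is proved in Section 5 and Theorem \ref{T2} in Section 6. The Appendix treats the Volterra equation.

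The letter $M$ stands for positive constants independent of $\ep$. On $\mathbb C^2$ we use the maximum norm and multiply componentwise, and $\one=(1,1)^T$.

\section{Formulation as a dynamical system}

As in \cite{IK,FH,DS}, we regard \eqref{tw} as an evolution equation in $\tau$. The state $U(\tau)$ consists of $x_j(\tau)$, $x_j'(\tau)$ and $x_j(\tau+\cdot)\in C^1([-1,1])$, $j=1,2$, taken modulo a common additive constant. The symmetry $x_j(\tau)\mapsto-x_j(-\tau)$ defines a reverser $S$.

Let $\Phi(r)=r^2/2+r^3/3$. Differentiation shows that the following smooth functions of $U$ are first integrals:
\begin{align*}
C&=c^2x_1'+\frac{c^2}{w}x_2'-\int_{\tau-1}^{\tau}\big[F(r_1)+F(r_2)\big]dv,\\
E&=\frac{c^2}{2}\Big(x_1'^2+\frac{x_2'^2}{w}\Big)+\Phi(r_1)+\Phi(r_2)\\
&\qquad-\int_\tau^{\tau+1}\big[F(r_1(v-1))x_2'(v)+F(r_2(v-1))x_1'(v)\big]dv.
\end{align*}
The first appears in \cite{FH,DS}. If the strains are bounded, the averages of $x_1'$, $x_2'$ and $(r_1+r_2)/2$ over a long interval agree up to $o(1)$. Hence
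\begin{align}
C=\frac{\ep^2}{c_0^2}\langle r_1+r_2\rangle-\langle r_1^2+r_2^2\rangle+o(1),\label{avg}
\end{align}
with no error term for the average of periodic strains over a period. Since $F$ is quadratic, for each small constant $\bar r$ the transformation
\begin{align}
\ti x_j=\frac{x_j-\bar r\tau}{1+2\bar r},\qquad \ti c^2=\frac{c^2}{1+2\bar r},\qquad
\ti C=\frac{C-2\bar r(\ep^2/c_0^2-\bar r)}{(1+2\bar r)^2}\label{pre}
\end{align}
maps solutions to solutions.

Put $\theta=(1+\mu)/2$, $\sigma=c^2/(1+w)$, $\rho_1(\tau)=r_1(\tau-\theta)$ and $\rho_2(\tau)=r_2(\tau-1+\theta)$. The reversal becomes $(\rho_1,\rho_2)(\tau)\mapsto(\rho_2,\rho_1)(-\tau)$, and
\begin{align}
-\sigma\rho''=L(-i\partial_\tau)(\rho+\rho^2),\qquad
L(k)=\begin{pmatrix}1&-\beta(k)\\-\beta(-k)&1\end{pmatrix},\label{rho}
\end{align}
where $\beta(k)=e^{-i\mu k}(\cos k+i\mu\sin k)$. For real $k$ write $\beta=|\beta|e^{i\phi}$, with $\phi$ continuous and $\phi(0)=0$. The shifts were chosen so that $\phi=O(k^3)$. The eigenvalues of $L$ are
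\[
\la_\pm=1\pm\sqrt{1-(1-\mu^2)\sin^2k},
\]
with eigenvectors $(e^{i\phi/2},e^{-i\phi/2})^T$ for $\la_-$ and $\ee=(ie^{i\phi/2},-ie^{-i\phi/2})^T$ for $\la_+$. Let $\Pi_\pm$ be the eigenprojections and $\Pi=\Pi_-(0)$, so that $\Pi\one=\one$ and $|\Pi|=1$. Define
\[
D_\pm=\sigma k^2-\la_\pm,\qquad {\cal K}=(\sigma k^2-L)^{-1}L .
\]

\begin{lm}\label{lin}
For small $\ep$, the only positive zero of $D_+D_-$ is a simple zero $s=s_0+O(\ep^2)$ of $D_+$, and $s_0>\sqrt2$. Near the origin, $D_-$ has a double zero at $0$ and zeros $\pm i\ka$, with $\ka=\ka_0(1+O(\ep^2))$. In the strip $\Sigma=\{|\Im k|\le\ka/2\}$,
\begin{align}
&{\cal K}(k)=\frac{\Pi}{\al(k^2+\ka^2)}+O(1)&&\text{for }|\Re k|\le1,\label{K1}\\
&|{\cal K}(k)|+|(\sigma k^2-L)^{-1}|\le\frac{M(k_0)}{|k-s|}&&\text{for }\Re k\ge k_0>0.\label{K2}
\end{align}
\end{lm}
{\bf Proof.} We have $|\la_\pm'|\le(1-\mu^2)|\sin k|<2\sigma k$ for $k>0$, so $D_\pm'>0$ there (compare \cite{FW}). Also $D_-(0)=0$ and $D_+(0)=-2$. At $\ep=0$ we have $\sigma<1/2$ and $\sigma s_0^2>1$. This proves the statements on real zeros, and \eqref{K2} follows. The even analytic function
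\[
D_-/\la_-=\ep^2/c_0^2+\al k^2+O(\ep^2k^2+k^4)
\]
factors as $(k^2+\ka^2)(\al+O(|k|^2+\ep^2))$. In $\Sigma$ we have $|k|^2+\ka^2\le M|k^2+\ka^2|$. Since $\Pi_-=\Pi+O(k^3)$, we obtain \eqref{K1}. \hfill$\Box$

\section{Reduced system of ordinary differential equations}

At $c=c_0$ the center subspace has dimension five. It is spanned by the states at $\tau=0$ of the linear solutions
\begin{align}
(\tau,\tau),\qquad \Big(\frac{\tau^2}2,\frac{\tau^2}2+\frac\mu2\Big),\qquad \Big(\frac{\tau^3}6,\frac{\tau^3}6+\frac{\mu\tau}2\Big),\label{basis}
\end{align}
and of the two solutions with frequencies $\pm s_0$. We use the center manifold theorem of \cite{IK}, verified for this lattice in \cite{FH} and \cite[Section 3]{DS}, in the following form.

{\it For each $m$ and for $c$ near $c_0$, there is a locally invariant five-dimensional manifold through $0$, of class $C^m$ jointly with $c^2$. It is invariant under $S$, it is tangent to the center subspace when $c=c_0$, and it contains every solution that stays in a fixed neighborhood of $0$ for all $\tau$.}

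We fix a large $m$.

\begin{lm}\label{red}
The part of this manifold where $C=0$ has coordinates $\xi=(a,p,z)\in\mathbb R^2\times\mathbb C$, smooth in $\ep^2$, in which $S\xi=(a,-p,\bar z)$ and
\begin{align}
&a'=p,\qquad p'=\ka^2a-a^2/\al+R_1,\qquad z'=isz+R_2,\label{ode}\\
&\rho=a\one+z\ee(s)+\bar z\bar\ee(s)+O(\ep^2|\xi|+|\xi|^2),\label{obs}\\
&E=\al(p^2-\ka^2a^2)+\tfrac23a^3+b|z|^2+R_3 .\label{en}
\end{align}
Here $b=b_0+O(\ep^2)$ with $b_0>0$. The functions $R_1,R_2$ are $O(|\xi|^2)$. In $R_1$ there is no $ap$ term and the coefficient of $a^2$ is $O(\ep^2)$. In $R_2$ there are no $a^2,ap,p^2$ terms. Finally, $R_3$ is $O(\ep^2)(p^2-\ka^2a^2)$ plus a function of order $|\xi|^3$ in which the coefficient of $a^3$ is $O(\ep^2)$.
\end{lm}
{\bf Proof.} At $c_0$, the linear part of $C$ equals $-2\al$ on the third solution in \eqref{basis} and vanishes on the other four basis vectors. So $C=0$ is a smooth four-dimensional submanifold, invariant under $S$. Let $a,p$ be the coefficients of the first two solutions in \eqref{basis}, on which $\rho(0)=\one$ and $\rho(0)=0$ respectively. Normalize $z$ by $\ee$. This gives \eqref{obs}, and a linear change $O(\ep^2)$-close to the identity gives the linear part of \eqref{ode}.

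The operator $p\partial_a+\ka^2a\partial_p-is$ is uniformly invertible on quadratic polynomials in $(a,p)$. Adding such a polynomial to $z$ therefore removes the stated terms from $R_2$. We then take $a'$ as the new $p$. These changes respect $S$, which excludes $ap$ from $R_1$. The solution $x_j=\ep^2\tau/c_0^2$ has $C=0$ and is an equilibrium with $\xi=(\al\ka^2,0,0)+O(\ep^4)$. Hence the coefficient of $a^2$ in $p'$ is $-1/\al+O(\ep^2)$.

The energy has no linear part. Its quadratic part $E_2$ is conserved by the linear flow, so it is a combination of $p^2-\ka^2a^2$ and $|z|^2$. On the second solution in \eqref{basis},
\[
E_2=\frac{1+\mu^2}4-\int_0^1(2v-1)v\,dv=\al.
\]
The $a^2p$ terms in $E'=0$ then give the coefficient $2/3$.

To find the sign of $b_0$, average $E_2$ over a period of the oscillatory linear solution at $c_0$. Set
\[
f_1=\theta x_1'(\tau)+(1-\theta)x_2'(\tau+1),\qquad f_2=\theta x_1'(\tau+1)+(1-\theta)x_2'(\tau).
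\]
Since $\langle r_jr_j'\rangle=0$, the integral in $E_2$ has mean $\sum_j\langle r_jf_j\rangle$. The kinetic term is $\theta x_1'^2+(1-\theta)x_2'^2$, with mean $\frac12\sum_j\langle f_j^2+\theta(1-\theta)r_j'^2\rangle$. Therefore
\[
b_0|z|^2=\frac12\sum_{j=1}^2\big\langle(r_j-f_j)^2+\theta(1-\theta)r_j'^2\big\rangle>0 .\qquad\Box
\]

From now on a dot means $d/dt$, where $t=\ka\tau$. Let
\[
a=\al\ka^2A,\qquad p=\al\ka^3P,\qquad z=\ell Z,\qquad \ka^3\le\ell\le\ka^2 .
\]
For $X=(A,P,Z)$ and $\Omega=s/\ka$ we obtain
\begin{align}
\dot A=P,\qquad \dot P=A-A^2+g_1,\qquad \dot Z=i\Omega Z+g_2 .\label{sc}
\end{align}
By Lemma \ref{red}, $g=(g_1,g_2)$ and $Dg$ vanish at $0$, and on bounded sets
\begin{align}
\|g\|_{C^3}\le M\ell/\ka^2,\qquad |g(A,P,0)|\le M\ka^2(A^2+P^2).\label{g}
\end{align}
The planar system with $g=0$ has the first integral $H=P^2/2-A^2/2+A^3/3$ and the homoclinic solution
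\[
h=(A_0,\dot A_0),\qquad A_0=\tfrac32\,\sech^2(t/2).
\]
Its linearization $\dot Y={\cal A}(t)Y$ along $h$ has solutions $\varphi_1=\dot h$ and $\varphi_2$ with
\begin{align}
|\varphi_1|\le Me^{-|t|},\quad |\varphi_2|\le Me^{|t|},\quad \nabla H(h)\cdot\varphi_1=0,\quad\nabla H(h)\cdot\varphi_2=1.\label{phi}
\end{align}

We shall use the usual Lyapunov--Perron constructions of invariant manifolds \cite{V}. In their integral equations, $\Omega$ appears only through the factor $e^{i\Omega t}$ of modulus one. The estimates are therefore uniform in $\ep$.

Take $\ell=\ka^3$. By \eqref{g} and \eqref{phi}, one branch of the unstable manifold of $0$ is a solution $X^u$, continuous in $\ep$, with
\begin{align}
P^u(0)=0,\qquad |X^u(t)-(h(t),0)|\le M\ka^2e^{t}\quad(t\le1).\label{Xu}
\end{align}
The solution $X^s(t)=SX^u(-t)$ lies on the stable manifold, and $E=0$ on both. Define the splitting
\[
d=\Im z^u(0)=O(\ka^5),\qquad\text{so that}\qquad \xi^u(0)-\xi^s(0)=(0,0,2id).
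\]
We also write $\rho_*(\tau)=\al\ka^2A_0(\ka\tau)=R(\tau)+O(\ep^4)$.

\section{Integral formulation of the splitting}

Write $(u\star v)(k)=\int_0^ku(j)v(k-j)\,dj$, and let ${\cal K}_0$ be ${\cal K}$ at $\ep=0$. The following lemma is proved in the Appendix.

\begin{lm}\label{vol}
The equation $u={\cal K}_0\,(u\star u)$ on $(0,s_0)$ has a unique continuous solution with $u(k)=6\al k\one+O(k^3/(s_0-k))$. If $v$ is measurable, $0\le v\le Mk^3/(s_0-k)$, and $v\le|{\cal K}_0|\,((2|u|+v)\star v)$, then $v=0$. The number
\begin{align}
\Theta(w)=\frac{2\pi\la_+(s_0)}{D_+'(s_0)}\,\Im\big[e^{-i\phi(s_0)/2}(u_1\star u_1)(s_0)\big],\label{Theta}
\end{align}
with $D_+$ taken at $\ep=0$, is real analytic in $w\in[1,\infty)$ and is not identically zero.
\end{lm}

This gives part (3) of Theorem \ref{T1}. The aim of this section is the following formula.

\begin{lm}\label{split}
As $\ep\to0$, $2d=(\Theta(w)+o(1))e^{-\pi s_0/\ka_0}$.
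\end{lm}
{\bf Proof.} {\it Step 1: an equation for the Fourier transform.} Let $\rho^u,\rho^s$ be the strains of $X^u,X^s$. Choose a smooth $\chi$ with $\chi=1$ for $\tau\le-1$ and $\chi(\tau)+\chi(-\tau)=1$. Put $\ti\rho=\chi\rho^u+(1-\chi)\rho^s$, so that $\ti\rho_2(\tau)=\ti\rho_1(-\tau)$. Then
\begin{align}
|\partial_\tau^j(\ti\rho-\rho_*\one)|\le M\ka^4e^{-\ka|\tau|},\qquad j=0,1,2.\label{app}
\end{align}
For $j=0$ this follows from \eqref{obs} and \eqref{Xu}. For $j=2$, apply \eqref{rho} to $\rho^u,\rho^s$ and use $L(k)\one=O(k^2)$. The first derivatives follow by interpolation.

For $|\tau|\le5$, the difference $\xi^u-\xi^s$ obeys the linear part of \eqref{ode} up to a relative error $O(\ep^2)$. Hence, in $C^1([-5,5])$,
\[
\rho^u-\rho^s=\Delta+O(\ep^2|d|),\qquad \Delta=2id\,e^{is\tau}\ee(s)+{\rm c.c.}
\]
Let ${\cal L}=-\sigma\partial_\tau^2-L(-i\partial_\tau)$, so that ${\cal L}\Delta=0$. The residual ${\cal R}={\cal L}\ti\rho-L(-i\partial_\tau)\ti\rho^2$ is supported in $[-3,3]$. There it equals the commutator $[{\cal L},\chi](\rho^u-\rho^s)$ up to $O(\ep^2|d|)$. Thus
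\[
{\cal R}={\cal L}(\chi\Delta)+O(\ep^2|d|)=O(|d|).
\]

Use the transform $\hat f(k)=\frac1{2\pi}\int e^{-ik\tau}f\,d\tau$. Let $q,n,q_*,n_*$ be the transforms of $\ti\rho,\ti\rho^2,\rho_*,\rho_*^2$. They are analytic near $\Sigma$, and
\begin{align}
(\sigma k^2-L)q=Ln+\hat{\cal R},\qquad q_*=\frac{3\al k}{\sinh(\pi k/\ka)},\qquad n_*=\al(k^2+\ka^2)q_* .\label{FT}
\end{align}
The transform of $\chi\Delta$, continued from $\Im k>0$, has principal part $-d\,\ee(s)/(\pi(k-s))$ at $s$. So
\[
\Pi_+\hat{\cal R}(s)=-\frac d\pi D_+'(s)\ee(s)+O(\ep^2|d|).
\]
Apply $\Pi_+$ to \eqref{FT} at $k=s$ and use $n_2(s)=\overline{n_1(s)}$. This yields
\begin{align}
d=(1+O(\ep^2))\frac{\pi\la_+(s)}{D_+'(s)}\,\Im\big[e^{-i\phi(s)/2}n_1(s)\big].\label{d}
\end{align}

By \eqref{FT}, $\Pi_-\hat{\cal R}$ has a double zero at $0$. It is $O(|d|)$ on a fixed complex neighborhood of $[-1,1]$, and so it is $O(|d||k|^2)$ there. Lemma \ref{lin} now gives, in $\Sigma$,
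\begin{align}
&|q-q_*\one|\le\frac{|n-n_*\one|+M|d|}{\al|k^2+\ka^2|}+M|n|&&\text{for }|\Re k|\le1,\label{low}\\
&|q|\le M(k_0)\frac{|n|+|d|}{|k-s|}&&\text{for }\Re k\ge k_0.\label{high}
\end{align}
We use \eqref{high} only outside the rectangle $|\Re k-s|<\ka$, $|\Im k|<\ka/2$. Inside it, $q$ is bounded by the maximum principle.

\smallskip
{\it Step 2: a weighted estimate.} For real $k$ define
\[
\gamma(k)=\sup_{|y|\le\ka/2}|(q-q_*\one)(k+iy)|,\qquad \Gamma(k)=\sup_{l\ge k}\gamma(l).
\]
The function $\gamma$ is even, and $\gamma\le M\ka^3/(1+k^2)$ by \eqref{app}. For a suitable $M_0\ge6\al$,
\[
|q_*(k+iy)|\le\gamma_*(k):=(6\al|k|+M_0\ka)e^{-\pi|k|/\ka}\qquad(|y|\le\ka/2).
\]
We claim that there are constants $B\ge1$ and $\Lambda$ such that
\begin{align}
\Gamma(k)\le BW(k),\qquad W(k)=\frac{(\ka+k)^3}{s-k}\,e^{\Lambda k^2-\pi k/\ka},\qquad 0\le k\le s-\ka.\label{claim}
\end{align}
We choose constants $K$, $B$, $k_0\le1/2$ and $\Lambda$ in this order, and then take $\ka$ small. In this step, $M$ does not depend on any of the four constants.

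Given $K\ge1$, \eqref{claim} holds strictly on $[0,K\ka]$ for large $B$. Suppose that $k>K\ka$ is the first point where $\Gamma(k)=BW(k)$, and let $l\ge k$. Write $n(l+iy)$ as a convolution along the line of height $y/2$. Then $|(n-n_*\one)(l+iy)|$ is at most the convolution of $2\gamma_*+\gamma$ and $\gamma$ at $l$. The part where one of the two arguments exceeds $k$ is at most
\[
M\ka^2\Gamma(k)+2\Gamma(0)\int_k^\infty\gamma_*\le M\ka^2\Gamma(k)+M\ka^4\gamma_*(k)\le M\ka^2BW(k).
\]
Consequently,
\begin{align}
|(n-n_*\one)(l+iy)|\le N(l)+M\ka^2BW(k),\qquad N(l)=\int_{l-k}^k(2\gamma_*+\Gamma)(j)\Gamma(l-j)\,dj,\label{N}
\end{align}
where $N(l)=0$ for $l\ge2k$. Also $|n_*(l+iy)|\le M(\ka+l)^3e^{-\pi l/\ka}\le MW(k)$.

{\it Case 1: $k\le k_0$.} Since $\Gamma$ is nonincreasing,
\begin{align*}
N(l)\le N(k)&\le BW(k)\int_0^k\big(12\al j+2M_0\ka+MB(\ka+j)^3\big)\frac{(\ka+k-j)^3}{(\ka+k)^3}\,dj\\
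&\le\al k^2BW(k)\Big(\frac35+\frac MK+MBk_0^2\Big).
\end{align*}
For $l\ge1$ we have $N(l)=0$, and $n_*$ and $\gamma_*$ are $O(e^{-\pi/\ka})=O(\ka^2W(k))$. So \eqref{d} gives $|d|\le M\ka^2BW(k)$, and \eqref{high} gives $\gamma(l)\le M\ka BW(k)$ for $l\ge1$. For $k\le l\le1$ we have $|(l+iy)^2+\ka^2|\ge k^2$, and \eqref{low} gives
\[
\gamma(l)\le BW(k)\Big(\frac35+\frac MK+\frac MB+MBk_0^2\Big).
\]
Choose $K$ large, then $B$ large, then $k_0$ small. We obtain $\Gamma(k)\le\frac45BW(k)$, a contradiction.

{\it Case 2: $k>k_0$.} Let $M'$ denote constants that may depend on $B$ and $k_0$ but not on $\Lambda$. For $0\le j\le k$,
\[
2\gamma_*(j)+\Gamma(j)\le M'\frac{\ka+j}{s-j}\,e^{\Lambda j^2-\pi j/\ka}.
\]
On the range of integration in \eqref{N}, both $(\ka+j)/(s-l+j)$ and $(\ka+l-j)/(s-j)$ are at most $1+(l-k)/\ka$. Moreover, $\int_0^le^{-2\Lambda j(l-j)}dj\le2/(\Lambda k_0)$. For $l\le2k$ and small $\ka$, we have $\Lambda(l^2-k^2)\le(\pi-3)(l-k)/\ka$. Hence, for all $l\ge k$,
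\[
N(l)+|n_*(l+iy)|\le\frac{M'}\Lambda(s-k)W(k)\,e^{-2(l-k)/\ka}.
\]
Insert this into \eqref{N}, \eqref{d} and \eqref{high}. Use the inequality
\[
(s-k)e^{-2(l-k)/\ka}\le\ka+|l-s|,
\]
both at the given $l$ and at $l=s$. The rectangle around $s$ lies in $\{\Re\ge k\}$, so the maximum principle applies. Since also $\gamma_*(k)\le M'W(k)/\Lambda$, we get $\Gamma(k)\le M'(\Lambda^{-1}+\ka)W(k)$. This is a contradiction for large $\Lambda$, and \eqref{claim} is proved.

\smallskip
{\it Step 3: the limit.} Put $u^\ep(k)=e^{\pi k/\ka}q(k)$. By \eqref{claim} and the monotonicity of $\Gamma$,
\[
|u^\ep(k)|\le M\frac{\ka+k}{\ka+s-k},\qquad \sup_{l\ge k}|q(l)|\le\frac M\ka e^{-\pi k/\ka}\qquad(0\le k\le s).
\]
Since $\|q\|_{L^1}\le M\ka^2$, it follows that
\begin{align}
e^{\pi k/\ka}n(k)=(u^\ep\star u^\ep)(k)+O(\ka)\qquad(0\le k\le s),\label{conv}
\end{align}
and the integrand in $u^\ep\star u^\ep$ is uniformly bounded. In particular, $d=O(e^{-\pi s/\ka})$. For each fixed $k\in(0,s_0)$, \eqref{FT} then gives $u^\ep={\cal K}_0(u^\ep\star u^\ep)+o(1)$.

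Along any sequence $\ep\to0$, let $v=\limsup|u^\ep-u|$. By \eqref{claim}, $v\le Mk^3/(s_0-k)$. By Fatou's lemma, $v\le|{\cal K}_0|((2|u|+v)\star v)$. Lemma \ref{vol} gives $v=0$. Dominated convergence in \eqref{conv} now shows that $e^{\pi s/\ka}n(s)\to(u\star u)(s_0)$. Since $s/\ka=s_0/\ka_0+O(\ep)$, the lemma follows from \eqref{d}. \hfill$\Box$

\section{Generalized homoclinic solutions}

In this section $\ell=\eta\ka^2$, where $\eta$ is a small fixed constant. By \eqref{g} and \eqref{en}, on bounded sets,
\begin{align}
\|g\|_{C^3}\le M\eta,\qquad E/\ell^2=b_0|Z|^2+O(\ka^2)\quad\text{in }C^2.\label{E2}
\end{align}

\begin{lm}\label{cs}
There are $\eta_1,\eta>0$ with the following property. For small $\ep$ and each $|\zeta|\le2$, the system \eqref{sc} has exactly one solution on $t\ge0$ with
\[
P(0)=0,\qquad Z(0)=\zeta,\qquad |(A,P)-h|\le\eta_1,\qquad |Z|\le3 .
\]
It is continuous in $(\ep,\zeta)$. With $J=|z(0)-z^s(0)|$, its strains are $\rho=\rho_*\one+O(J+\ep^3)$. It converges exponentially to a periodic solution, which is $0$ if $J=0$. On that solution, $\bar r=\frac12\langle\rho_1+\rho_2\rangle=O(J^2/\ep^2)$, and the maximum and minimum of each $\rho_j-\bar r$ are $\pm2J(1+O(\ep^2))$.
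\end{lm}
{\bf Proof.} Put $Y=(A,P)-h$. Since $\varphi_1(0)$ has a nonzero second component, the problem $\dot Y={\cal A}Y+f$, $Y_2(0)=0$, has a bounded solution operator ${\cal G}$ on the spaces with norm $\sup_{t\ge0}e^{-\varsigma t}|\cdot|$, $0\le\varsigma\le1/2$. Cut off the nonlinear terms outside $|Y|\le\eta_1$, $|Z|\le3$. For $\eta\ll\eta_1\ll1$, the equations
\[
Y={\cal G}(0,g_1-Y_1^2),\qquad Z(t)=e^{i\Omega t}\zeta+\int_0^te^{i\Omega(t-t')}g_2\,dt'
\]
define a contraction for $\varsigma=1/5$. As in the center-stable manifold theorem \cite{V}, $Y(0)$ is a $C^2$ function of $\zeta$, with bounds uniform in $\ep$. By \eqref{g}, $\sup|Y|\le M(\eta\sup|Z|+\ka^2)$. Conservation of $E$ gives $|Z|^2=|\zeta|^2+O(\ka^2)$. So the cutoff is never active, and $\rho=\rho_*\one+O(J+\ep^3)$.

The solution is attracted exponentially, with asymptotic phase, to the two-dimensional center manifold of \eqref{sc}. This manifold is a graph over $Z$, uniformly of class $C^2$, on which $|(A,P)|\le M\eta|Z|$. By \eqref{E2}, $E=b_0|z|^2(1+O(\ka^2))$ on it. Its level curves are therefore periodic orbits, and the energy of our solution is nonnegative.

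Regard $E/\ell^2$ as a function of $\zeta$. It is nonnegative, it vanishes at $\zeta=Z^s(0)$, and it equals $b_0|\zeta|^2+O(\ka^2)$ in $C^2$. Taylor's formula at its minimum gives $E=b_0J^2(1+O(\ka^2))$. Thus $|z|=J(1+O(\ep^2))$ on the limiting orbit.

On that orbit $\xi=O(J)$, $z'=isz+O(\ep^2J)$ and $a''=O(\ep^2J)$. The period is bounded, so $a-\langle a\rangle$ and $\langle z\rangle$ are $O(\ep^2J)$. By \eqref{obs},
\[
\rho-\bar r\one=z\ee+\bar z\bar\ee+O(\ep^2J),
\]
which gives the extreme values. The bound on $\bar r$ follows from \eqref{avg} with $C=0$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{T1}(1).} Consider a parameter value $\ep_1$ and a number $J$ with $|d(\ep_1)|\le J\le\eta\ka(\ep_1)^2$. In Lemma \ref{cs}, choose the real initial value
\[
z(0)=\Re z^s(0)+\sqrt{J^2-d^2}.
\]
Then $|z(0)-z^s(0)|=J$ and $SX(0)=X(0)$. Reflection extends the solution to an odd solution of \eqref{tw} on $\mathbb R$.

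Apply \eqref{pre} with the number $\bar r$ of Lemma \ref{cs}. The new functions $x_j'$ converge exponentially to periodic functions of mean zero. So the new $x_j$ are bounded and converge to periodic solutions. The new parameter $\ep_2$ and the new amplitude $I_2$ are continuous in $(\ep_1,J)$, and
\[
\ep_2^2=\ep_1^2+O(J^2/\ep_1^2),\qquad I_2=2J(1+O(\ep_1^2)).
\]

Given $(\ep,I)$ as in the theorem, let $(\ep_1^2,2J)$ range over the rectangle
\[
|\ep_1^2-\ep^2|\le M_1I^2/\ep^2,\qquad |2J-I|\le M_1\ep^2I,
\]
with $M_1$ large and then $\eta_0$ small. The inequality $J\ge|d(\ep_1)|$ holds throughout. For $I\ge\ep^4$ this is because $d$ is exponentially small. For $I\le\ep^4$, it follows from Lemma \ref{split} and $1/\ep_1-1/\ep=o(1)$.

The map $(\ep_1^2,2J)\mapsto(\ep^2+\ep_1^2-\ep_2^2,\ I+2J-I_2)$ sends the rectangle into itself. By Brouwer's theorem it has a fixed point, at which $\ep_2=\ep$ and $I_2=I$. Since $I^2/\ep^2\le I$, the strains are $R+O(I+\ep^3)$. \hfill$\Box$

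\medskip\noindent
{\bf Proof of Theorem \ref{T1}(2).} We may assume $I=I(x)\le\ep^4$. Averaging far out in \eqref{avg} gives $C=O(\ep^2I)$. Hence \eqref{pre}, with some $\bar r=O(I)$, produces a solution with $C=0$. This changes $1/\ka_0$ by $O(\ep)$, and it multiplies the oscillation of the strains by $1+O(\ep^4)$. We work with the new solution.

Both $x_j''$ and $x_j(\tau+2)-x_j(\tau)$ are $O(\ep^2)$, so $U=O(\ep^2)$. The solution thus lies on the manifold of Lemma \ref{red}, with $\xi=O(\ep^2)$. By \eqref{ode}, $a''$ and $z'-isz$ are $O(\ep^4)$, and interpolation gives $a'=O(\ep^3)$. Comparing \eqref{obs} with $R\one$ over one period $2\pi/s$ shows that
\[
|a-\rho_*|+|z|\le M\eta_0\ep^2.
\]
Since $\ddot A$ is bounded, interpolation also gives $|P-\dot A_0|\le M\sqrt{\eta_0}$. After a shift of $t$ by $O(\sqrt{\eta_0})$, we have $P(0)=0$.

For small $\eta_0$, both $X(t)$ and $SX(-t)$ are among the solutions of Lemma \ref{cs}. Their values of $J$ are $|z(0)-z^s(0)|$ and $|z(0)-z^u(0)|$, and one of these is at least $|d|$. At the corresponding end, the strains oscillate over an interval of length at least $4|d|(1-M\ep^2)$. Therefore $I\ge2|d|(1-M\ep^2)$, and Lemma \ref{split} completes the proof. \hfill$\Box$

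\section{Homoclinic solutions with two humps}

We return to $\ell=\ka^3$ and put $\delta=d/\ka^3=O(\ka^2)$. By \eqref{en}, the first integral ${\cal H}=E/(2\al^3\ka^6)$ has the form
\begin{align}
{\cal H}=H(A,P)+b_1|Z|^2+G(X),\qquad b_1=\frac{b_0}{2\al^3}>0,\label{Hs}
\end{align}
where $\|G\|_{C^2}\le M\ka$ and $G,DG$ vanish at $0$. Because $b_1$ is positive, the unstable orbit passes inside the loop $h$ and turns back toward a second hump. The next lemma makes this precise.

\begin{lm}\label{ret}
For small $\ep$ with $\delta\ne0$, there is a time $T=\log(1/|\delta|)+O(1)$, continuous in $\ep$, such that $X^u=(h,0)+O(\ka^2)$ on $(-\infty,T]$ and
\[
P^u(T)=0,\qquad \Im Z^u(T)=2\delta\,(\cos\Omega T+O(\ka)).
\]
\end{lm}
{\bf Proof.} Write $X^u-X^s=(Y,V)$ for $t\ge0$, so that $Y(0)=0$ and $V(0)=2i\delta$. Let $T_0=\log(1/|\delta|)-\Lambda_1$, where $\Lambda_1$ is a large constant. As long as $t\le T_0$ and $|(Y,V)|\le3|\delta|$, both solutions are $O(e^{-t})$. By \eqref{g} and \eqref{Xu},
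\[
\dot V=i\Omega V+O(\ka|\delta|e^{-t}),\qquad \dot Y={\cal A}Y+O(\ka|\delta|e^{-t}+\delta^2),
\]
with constants independent of $\Lambda_1$. The first equation gives $V=2i\delta e^{i\Omega t}+O(\ka|\delta|)$.

Write $Y=y_1\varphi_1+y_2\varphi_2$. Variation of constants gives
\[
|y_1\varphi_1|\le M(\ka|\delta|te^{-t}+\delta^2)\le M\ka|\delta|.
\]
For $y_2$ we use the energy. We have ${\cal H}(X^u)={\cal H}(X^s)=0$ and $\nabla{\cal H}(X^s)=(\nabla H(h),0)+O(\ka e^{-t})$. So \eqref{phi} gives
\[
y_2=\nabla H(h)\cdot Y=O(\ka|\delta|e^{-t}+\delta^2).
\]
Hence $|Y|\le M(\ka+e^{-\Lambda_1})|\delta|$. For large $\Lambda_1$ this improves the assumed bound, and all these estimates hold on $[0,T_0]$.

Let $\psi_\pm=A^u(T_0)\pm P^u(T_0)$. Since $h(t)\sim6e^{-t}(1,-1)$, for fixed $\Lambda_1$ and small $\ep$ we have
\[
\big|\psi_--12e^{\Lambda_1}|\delta|\big|\le M|\delta|,\qquad Z^u(T_0)=2i\delta e^{i\Omega T_0}+O(\ka|\delta|).
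\]
The equation ${\cal H}(X^u(T_0))=0$ now reads
\[
\psi_+\psi_-=(8b_1+o(1))\delta^2 .
\]
For a large fixed $\Lambda_1$, it follows that $\psi_+>0$ and that $\psi_-/\psi_+$ lies in a compact subset of $(1,\infty)$.

On any bounded time interval after $T_0$, $X^u$ follows the linear flow up to $O(\delta^2)$. In particular,
\[
2P^u=\psi_+e^{t-T_0}-\psi_-e^{T_0-t}+O(\delta^2),\qquad \dot P^u=A^u+O(\delta^2)>0.
\]
So $P^u$ has exactly one zero $T$ in a sufficiently long interval of fixed length after $T_0$. This zero is simple and therefore continuous in $\ep$. Finally, $Z^u(T)=2i\delta e^{i\Omega T}+O(\ka|\delta|)$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{T2}.} If $X^u$ meets the fixed set $\{P=0,\ \Im Z=0\}$ of $S$, it is a reversible homoclinic orbit to $0$. Then $x_j'$ and $r_j$ decay exponentially. After a translation in $\tau$ and the addition of a constant, $x$ is a bounded odd solitary wave.

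Suppose first that the zeros of $\delta(\ep)$ accumulate at $0$. At each of them $X^u(0)$ is fixed by $S$, and we obtain a solitary wave with $r_j=R+O(\ep^3)$.

Otherwise $\delta\ne0$ on some interval $(0,\ep_1]$. There $\Omega T$ is continuous, and it tends to infinity as $\ep\to0$. For every large $n$, there is a subinterval on which $\Omega T$ passes from $n\pi$ to $(n+1)\pi$ and stays between these values. By Lemma \ref{ret}, $\Im Z^u(T)$ has opposite signs at its ends, so it vanishes at some $\ep_n$. Since $\Omega T$ is bounded on compact subsets of $(0,\ep_1]$, we have $\ep_n\to0$. Reflection about $T$ gives \eqref{two} with $\tau_n=T/\ka$.

If $w\notin{\cal W}$, Lemma \ref{split} shows that the second case occurs and that $T\sim\pi s_0/\ka_0$. Then $s\tau_n=\Omega T\sim\pi s_0^2/\ka_0^2$ and $\Omega T\sim n\pi$, which give the stated asymptotics. \hfill$\Box$

\section{Appendix: proof of Lemma \ref{vol}}

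Here $\ep=0$, and we allow $\mu=0$, that is, $w=1$. In that case $s_0=2\cos(s_0/2)<3/2$. So $\beta$ does not vanish on $[0,s_0]$, and $s_0$ is analytic in $\mu$ at $\mu=0$ as well.

\subsection{Existence, uniqueness and analyticity}

As in Lemma \ref{lin}, ${\cal K}_0=\Pi/(\al k^2)+O(1/(s_0-k))$ on $(0,s_0)$. Let $\omega(k)=k^3e^{\Lambda k^2}/(s_0-k)$. For each $B\ge1$ and all large $\Lambda$,
\begin{align}
|{\cal K}_0|\,\big((12\al k+3B\omega)\star\omega\big)\le\tfrac45\,\omega .\label{contr}
\end{align}
Indeed, for $k\le k_0$ the left side is at most $(\frac35+MBk_0^2)\omega$, because $k\star k^3=k^5/20$. Fix $k_0$ small. For $k\ge k_0$, use $j(k-j)\le(s_0-j)(s_0-k+j)$ and $\int_0^ke^{-2\Lambda j(k-j)}dj\le2/(\Lambda k_0)$. The left side is then at most $M(B,k_0)\,\omega/\Lambda$.

Define
\[
{\cal T}v={\cal K}_0\big((6\al k\one+v)\star(6\al k\one+v)\big)-6\al k\one.
\]
The leading terms cancel, so $|{\cal T}0|\le M\omega$ with $M$ independent of $\Lambda$. For $B\ge5M$, \eqref{contr} shows that ${\cal T}$ is a contraction of the ball $|v|\le B\omega$. This gives $u$. Since $B$ may be arbitrarily large, \eqref{contr} also gives uniqueness and the assertion about $v$ in the lemma.

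After the substitution $k=s_0t$, ${\cal T}$ acts on the fixed Banach space of functions for which $t^{-3}(1-t)v$ is bounded and continuous on $(0,1)$. It is a quadratic polynomial map. It depends analytically on $\mu$, because $(1-t)\big({\cal K}_0(s_0t)-\Pi/(\al s_0^2t^2)\big)$ is analytic in $(t,\mu)$ near $[0,1]\times[0,1)$. The analytic implicit function theorem shows that $u$ is analytic in $\mu$. The form $(u\star u)(s_0)$ is bounded on the relevant space, so $\Theta$ is analytic too.

\subsection{The constant $\Theta$ near equal masses}

We show that $\partial_\mu\Theta\ne0$ at $\mu=0$. There $u=v_0\one$, where
\[
v_0=m_-\,(v_0\star v_0),\qquad \frac1{m_-}=\frac{(k/2)^2}{\sin^2(k/2)}-1 .
\]
For $0<k\le3/2$,
\[
\frac{k^2}{12}\le\frac1{m_-}\le\frac{k^2}{12}\,e^{k^2/10}.
\]
The left inequality follows from the positivity of the Taylor coefficients of $x^2/\sin^2x$, and the right one from $\sin x\ge x-x^3/6$. Put $\underline v=\frac k2e^{-k^2/4}$. Jensen's inequality gives $\underline v\star\underline v\ge\frac{k^3}{24}e^{-3k^2/20}$. Thus the monotone map $v\mapsto m_-(v\star v)$ preserves the order interval $[\underline v,k/2]$. Its iterates starting from $k/2$ converge to $v_0$, so
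\begin{align}
\tfrac k2e^{-k^2/4}\le v_0\le\tfrac k2 .\label{v0}
\end{align}

For general $\mu$, uniqueness gives $u_2=\bar u_1$. Write $u_1=e^{i\phi/2}(v_1+iv_2)$ with $v_1,v_2$ real. Then
\[
v_2=\frac{\la_+}{D_+}\,\Im\big[e^{-i\phi/2}(u_1\star u_1)\big].
\]
Let $N_0$ be the derivative of $-\Im[e^{-i\phi/2}(u_1\star u_1)]$ with respect to $\mu$ at $\mu=0$. There $\partial_\mu s_0=0$ and $\partial_\mu\phi=\tan k-k$. Using the identity
\[
\tan k-\tan j-\tan(k-j)=\tan k\,\tan j\,\tan(k-j),
\]
we obtain
\begin{align}
N_0=Q-2v_0\star(m_+N_0),\qquad Q=\tfrac12\tan k\,\big((v_0\tan k)\star(v_0\tan k)\big),\label{N0}
\end{align}
where
\[
0<m_+=-\frac{\la_+}{D_+}=\Big(1-\frac{k^2}{4\cos^2(k/2)}\Big)^{-1}\le\frac{s_0^2}{s_0^2-k^2}.
\]
The function $N_0$ is continuous on $[0,s_0]$, and iteration of \eqref{N0} shows that $N_0=O(k^6)$.

Let $\bar Q$ be $Q$ with $v_0$ replaced by $k/2$. By \eqref{v0}, $e^{-9/16}\bar Q\le Q\le\bar Q$. The Taylor coefficients of $\bar Q$ are nonnegative, so $\bar Q/k^6$ is increasing. Hence
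\[
2v_0\star(m_+\bar Q)\le s_0^2\,\bar Q\int_0^1\frac{t^6}{1+t}\,dt\le\frac{s_0^2}{12}\bar Q\le\frac3{16}\bar Q .
\]
By \eqref{N0}, $|N_0|\le\frac{16}{13}\bar Q$, and therefore
\[
N_0(s_0)\ge\Big(e^{-9/16}-\frac3{13}\Big)\bar Q(s_0)>0 .
\]
Since $\Theta=0$ at $\mu=0$, \eqref{Theta} gives $\partial_\mu\Theta<0$ there. This proves Lemma \ref{vol}. \hfill$\Box$

\end{document}
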